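\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{step}{Step}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fh}{\widehat{\F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\M}{\operatorname{M}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
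\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}

\begin{document}
\begin{center}
{\LARGE\bf Universal II$_1$ factors: the Haagerup property \vspace{2mm}\\ versus weak amenability}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that no separable II$_1$ factor contains all separable II$_1$ factors with the Haagerup property. More precisely, we give continuum many explicit free ergodic actions of $\F_2$ whose crossed products have the Haagerup property, such that every separable II$_1$ factor contains at most countably many of these crossed products. For weak amenability we find the opposite behavior. The von Neumann algebra of a treeable equivalence relation is weakly amenable if and only if it embeds into the crossed product of $\F_2$ acting on its profinite completion. All these algebras therefore embed into a single group factor.
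\end{abstract}

\section*{Introduction}

The hyperfinite II$_1$ factor embeds into every II$_1$ factor. Ozawa proved in \cite{Oz04} that there is no object at the other end of the scale: no separable II$_1$ factor contains all the others, and none has a unitary group containing all countable groups. His proof combines an uncountable family of quotients of a property~(T) group with a \emph{separability argument} that goes back to Connes \cite{Co80} and Popa \cite{Po86}. Among uncountably many representations in a separable factor, two are close on a finite set, and rigidity then forces them to have something in common.

Nicoara, Popa and Sasyk \cite{NPS07} obtained the same conclusion from the twisted group factors of $\Z^2 \rtimes \operatorname{SL}(2,\Z)$. So, universality already fails for Connes embeddable factors. Gaboriau and Popa \cite{GP05} used a separability argument to produce uncountably many orbit inequivalent actions of free groups. In the positive direction, Chifan, Drimbe and Ioana \cite{CDI23} embedded every separable II$_1$ factor into one with property~(T), and asked whether it always embeds into a group factor. Ma \cite{Ma26} has shown that ultraproduct factors do not, but the separable case is open.

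The obstructions in \cite{Oz04,NPS07,GP05} all come from a diffuse subalgebra with the relative property~(T). A factor with the \emph{Haagerup property} has no such subalgebra \cite{Po06}. This raises the question whether an approximation property restores universality: \emph{is there a separable II$_1$ factor that contains all separable II$_1$ factors with the Haagerup property?} We know of no earlier answer, even for crossed products by a fixed free group.

\emph{In this article,} we answer the question negatively. For treeable equivalence relations, we also answer its analogue for weak amenability, and there the answer is positive.
\begin{itemize}
\item We construct continuum many free ergodic actions of $\F_n$, for any $2 \leq n \leq \infty$, whose crossed products have the Haagerup property and of which \emph{only countably many embed into any given separable II$_1$ factor}. We also strengthen Ozawa's theorem on unitary groups: no separable II$_1$ factor has a unitary group containing all finitely generated groups with the Haagerup property.
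\item Let $\Fh$ be the profinite completion of $\F_2$. We prove that $\rL^\infty(\Fh) \rtimes \F_2$ is \emph{universal among the weakly amenable von Neumann algebras of treeable equivalence relations}. For instance, it contains $\rL^\infty(\operatorname{SO}(3)) \rtimes \Gamma$ for every countable free subgroup $\Gamma < \operatorname{SO}(3)$.
\item We deduce that the question of Chifan, Drimbe and Ioana has a positive answer for this class, with one group factor serving for all its members. We do not settle their question in general.
\end{itemize}

For the first result, we enlarge the Bernoulli action of $\F_2$ by a transformation that changes the signs on a prescribed union of spheres. As in \cite{NPS07}, two embeddings are compared through a representation in which their parameters get subtracted. Property~(T) is replaced by a norm estimate for products of projections along a random walk. The elementary step in this estimate, that measuring an anticommuting symmetry halves the squared norm, is familiar from the stabilizer formalism \cite{Go97}.

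The second result starts from the \emph{weak compactness} theorem of Ozawa and Popa \cite{OP10,Oz12} and from the approximation of free group actions by finite ones \cite{Bo03,Ke12}. We show that weak compactness turns this statistical approximation into a Cauchy sequence. A comparable passage from convergence in law to convergence of couplings holds for amenable von Neumann algebras, see \cite{GJNS22}.

\section{Preliminaries and notations} \label{sec.prelim}

A von Neumann algebra is called separable if its predual is. \emph{Embeddings} of tracial von Neumann algebras are unital and trace preserving. We say that $M$ \emph{stably embeds} into a II$_1$ factor $N$ if $M$ embeds into an amplification $N^t$. We write $\N = \{1,2,\ldots\}$ and $[m] = \{1,\ldots,m\}$, and we abbreviate `probability measure preserving' as pmp.

A tracial von Neumann algebra has the \emph{Haagerup property} if the identity is a pointwise $\|\cdot\|_2$-limit of trace preserving unital completely positive maps that are compact on $\rL^2$. We use the following facts.
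\begin{itemize}
\item The group von Neumann algebra $\rL(G)$ has the Haagerup property if and only if $G$ has it \cite{Ch83}. The property passes to subalgebras, corners, tensor products and increasing unions \cite{Jo02}.
\item Free groups have the Haagerup property. For groups, it passes to subgroups, direct products and extensions with finite kernel \cite{CCJJV}.
\item If $\Gamma$ has the Haagerup property, then so has the wreath product $(\Z/2\Z) \wr \Gamma$ \cite{CSV12}.
\end{itemize}

A von Neumann algebra is \emph{weakly amenable} if the identity is a pointwise weak$^*$ limit of normal finite rank maps with uniformly bounded completely bounded norms. It has the \emph{complete metric approximation property} (CMAP) if the bound can be taken equal to $1$. Free group factors have the CMAP \cite{DCH85}. For tracial algebras, the CMAP passes to subalgebras, matrix amplifications and increasing unions.

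Let $\cR$ be a countable pmp equivalence relation on a standard probability space $(X,\mu)$. We denote by $[\cR]$ its full group and by $\rL(\cR)$ its von Neumann algebra. A \emph{treeing} of $\cR$ is a countable family of partial isomorphisms generating $\cR$, such that every nontrivial reduced word in them has a negligible set of fixed points. We call $\cR$ \emph{treeable} if it has a treeing. For a free action of a free group, any free basis is a treeing of the orbit relation.

A pmp equivalence relation $\cS$ on $(Y,\nu)$ is a \emph{class bijective extension} of $\cR$ if there is a measure preserving map $\pi : Y \to X$ sending almost every $\cS$-class bijectively onto an $\cR$-class. Every $\vphi \in [\cR]$ then has a unique lift $\widetilde{\vphi} \in [\cS]$, whose fixed point set is the preimage of that of $\vphi$. So, $a u_\vphi \mapsto (a \circ \pi) u_{\widetilde{\vphi}}$ preserves the trace and defines an embedding of $\rL(\cR)$ into $\rL(\cS)$.

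\begin{definition}[Def.\ 3.1 in \cite{OP10}] \label{def.wc}
A pmp action $\Gamma \actson (X,\mu)$ is \emph{weakly compact} if there is a net of nonnegative functions $\eta_n \in \rL^2(X \times X,\mu \times \mu)$ such that
\begin{itemize}
\item both marginals of the measure $\eta_n^2 \, (\mu \times \mu)$ equal $\mu$,
\item $\|\eta_n - (v \otimes \overline{v}) \eta_n\|_2 \to 0$ for every unitary $v \in \rL^\infty(X)$,
\item $\|\eta_n - \eta_n \circ (g \times g)\|_2 \to 0$ for every $g \in \Gamma$.
\end{itemize}
\end{definition}

Compact actions are weakly compact, by Proposition 3.2 in \cite{OP10}. We also need the following special case of Theorem B in \cite{Oz12}, proved under the CMAP in Theorem 3.5 of \cite{OP10}.

\begin{theorem}[Ozawa--Popa, Ozawa] \label{thm.OP}
If $\rL(\cR)$ is weakly amenable, the action $[\cR] \actson (X,\mu)$ is weakly compact.
\end{theorem}

Finally, $s,t$ denote free generators of $\F_2$. We write $|g|$ for the word length and $d(g,h) = |g^{-1}h|$ for the metric on the Cayley tree. The left translation action of $\F_2$ on $\Fh$, with its Haar measure, is free and ergodic. We denote by $\cR_0$ its orbit relation and put
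$$M_0 := \rL(\cR_0) = \rL^\infty(\Fh) \rtimes \F_2 \; .$$

\section{Main results} \label{sec.main}

We state the results here. Their proofs are completed in Section \ref{sec.proofs}.

\subsection{Factors with the Haagerup property}

\begin{theorem} \label{thm.main}
Let $2 \leq n \leq \infty$. There are free ergodic pmp actions $\F_n \actson (X_\al,\mu_\al)$, indexed by the subsets $\al \subset \N$, such that the II$_1$ factors $M_\al = \rL^\infty(X_\al) \rtimes \F_n$ satisfy the following.
\begin{itemize}
\item Every $M_\al$ has the Haagerup property.
\item If $N$ is any separable II$_1$ factor, then $M_\al$ stably embeds into $N$ for at most countably many $\al$.
\end{itemize}
In particular, no separable II$_1$ factor contains all separable II$_1$ factors with the Haagerup property.
\end{theorem}

Nothing is assumed about $N$ besides separability. The actions are built from the following data.

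\begin{definition} \label{def.Galpha}
Let $\Lambda = \F_2 * \langle a \rangle \cong \F_3$ and let $X = \{\pm 1\}^{\F_2}$ carry the uniform product measure. For $\al \subset \N$, define the pmp action $\Lambda \actson^\al X$ by
$$(g \cdot x)(h) = x(g^{-1}h) \quad\text{for } g \in \F_2 \; , \qquad (a \cdot x)(h) = \begin{cases} -x(h) & \text{if } |h| \in \al \; , \\ x(h) & \text{if } |h| \notin \al \; . \end{cases}$$
Let $V$ be the elementary abelian $2$-group with basis $\{z\} \cup \{b_h \mid h \in \F_2\}$. Define $G_\al = V \rtimes \Lambda$, where $z$ is central and
$$g b_h g^{-1} = b_{gh} \quad\text{for } g \in \F_2 \; , \qquad a b_h a^{-1} = \begin{cases} z b_h & \text{if } |h| \in \al \; , \\ b_h & \text{if } |h| \notin \al \; . \end{cases}$$
We write $b = b_e$. The group $G_\al$ is generated by $\{s,t,a,b,z\}$.
\end{definition}

Sending $b_h$ to the coordinate function $x \mapsto x(h)$ identifies the unitary representations of $G_\al$ in which $z = -1$ with the covariant representations of $\Lambda \actson^\al C(X)$. In the same way,
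\begin{equation} \label{eq.corner}
\rL(G_\al) \, \frac{1-u_z}{2} \; \cong \; \rL^\infty(X) \rtimes_\al \Lambda \; .
\end{equation}

\begin{theorem} \label{thm.groups}
Every $G_\al$ has the Haagerup property. If $(N,\tau)$ is a separable tracial von Neumann algebra, there are at most countably many $\al$ for which some homomorphism $\pi : G_\al \to \cU(N)$ satisfies $\pi(z) \neq 1$.

In particular, $\cU(N)$ does not contain all finitely generated groups with the Haagerup property.
\end{theorem}

\subsection{Weakly amenable factors}

\begin{theorem} \label{thm.universal}
For a treeable pmp equivalence relation $\cR$ on $(X,\mu)$, the following are equivalent.
\begin{enumerate}
\item $\rL(\cR)$ is weakly amenable.
\item The action $[\cR] \actson (X,\mu)$ is weakly compact.
\item Some subrelation of $\cR_0$ is a class bijective extension of $\cR$.
\item $\rL(\cR)$ embeds into $M_0 = \rL^\infty(\Fh) \rtimes \F_2$.
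\item $\rL(\cR)$ has the CMAP.
\end{enumerate}
They hold for the orbit relation of every free, weakly compact pmp action of a countable free group.
\end{theorem}

The new implication is $2 \Rightarrow 3$. Since $\cR_0$ is itself treeable, $M_0$ belongs to the class for which it is universal. This class is large: already the profinite actions of free groups give uncountably many non-isomorphic factors \cite{OP10}.

\begin{corollary} \label{cor.group}
There is a countable ICC group $G$ such that $\rL(G)$ contains $\rL(\cR)$ for every treeable pmp equivalence relation $\cR$ with $\rL(\cR)$ weakly amenable. Moreover, all these algebras $\rL(\cR)$ have the Haagerup property.
\end{corollary}

So, for treeable relations, weak amenability implies the Haagerup property, and universality holds for the smaller class but fails for the larger one.

\subsection*{Organization of the article and the proofs}

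Section \ref{sec.gap} contains the spectral gap estimate behind Theorems \ref{thm.main} and \ref{thm.groups}. The two sections after it are independent of this estimate. In Section \ref{sec.lift}, we lift automorphisms of rooted trees to translations of $\Fh$. In Section \ref{sec.cover}, we cover every weakly compact action by transformations that are piecewise automorphisms of a rooted tree. Section \ref{sec.proofs} assembles the proofs.

\section{A spectral gap that is independent of the parameter} \label{sec.gap}

\begin{proposition} \label{prop.gap}
Let $\gamma \subset \N$ be nonempty and let $U$ be a unitary representation of $G_\gamma$ with $U(z) = -1$. Then every vector $\xi$ satisfies
$$\|\xi\| \leq 1800 \max_{g \in \{s,t,a,b\}} \|U(g)\xi - \xi\| \; .$$
\end{proposition}

The point is that the constant does not depend on $L := \min \gamma$. For large $L$, the action $\Lambda \actson^\gamma X$ agrees on a large ball with the one where $a$ acts trivially. We therefore use random walks that are much longer than $L$.

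We first treat Koopman representations. Let $m$ be any probability measure on $X$ that is quasi-invariant under $\Lambda \actson^\gamma X$, and let $\kappa$ be the associated unitary representation of $\Lambda$ on $\rL^2(X,m)$. For $g \in \F_2$, put $A_g = \kappa(gag^{-1})$ and let $B_g$ be the operator of multiplication by $x(g)$.

The transformation $gag^{-1}$ changes the sign of $x(h)$ exactly when $d(g,h) \in \gamma$. These transformations are commuting involutions, and $\kappa(\lambda)$ only depends on the transformation defined by $\lambda$. So, the $A_g$ are commuting self-adjoint unitaries. The same is true for the $B_g$, and
\begin{equation} \label{eq.comm}
A_g B_h = \begin{cases} - B_h A_g & \text{if } d(g,h) \in \gamma \; , \\ B_h A_g & \text{if } d(g,h) \notin \gamma \; . \end{cases}
\end{equation}
Since $0 \notin \gamma$, we can define the projections
$$P_g = \tfrac14 (1+A_g)(1+B_g) = \kappa(g) P_e \kappa(g)^* \; .$$

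\begin{lemma} \label{lem.path}
Let $e = g_0,g_1,\ldots,g_n$ be a nearest neighbor path in the Cayley tree of $\F_2$. Then
$$\|P_{g_n} \cdots P_{g_1} P_{g_0}\| \leq 2^{-(|g_n| - L + 1)/2} \; .$$
\end{lemma}
\begin{proof}
Put $D = |g_n|$. We may assume that $D \geq L$. Let $e = v_0,\ldots,v_D = g_n$ be the geodesic from $e$ to $g_n$. The path visits each of its vertices. For $0 \leq i \leq D-L$, let $l_i$ be the last time at which the path is at $v_i$, and let $r_i$ be the first time after $l_i$ with $d(v_i,g_{r_i}) = L$. This time exists because $d(v_i,g_n) \geq L$.

The times $r_i$ are distinct. Indeed, let $i < j \leq D-L$. After time $l_j$, the path stays in the component of the tree with $v_j$ removed that contains $g_n$. Hence $d(v_i,g_{r_j}) = (j-i) + L$, while $d(v_i,g_{r_i}) = L$.

Fix a vector $\zeta$ and write $\zeta_k = P_{g_k} \cdots P_{g_0} \zeta$. The vector $\zeta_{l_i}$ is fixed by $A_{v_i}$. For $l_i \leq k < r_i$, we have $d(v_i,g_k) < L$, so that $A_{v_i}$ commutes with $P_{g_k}$ by \eqref{eq.comm}. Therefore $\zeta' := \zeta_{r_i-1}$ is still fixed by $A_{v_i}$. Since $B := B_{g_{r_i}}$ anticommutes with $A_{v_i}$, we get $\langle B\zeta',\zeta' \rangle = 0$ and
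$$\|\zeta_{r_i}\|^2 \leq \bigl\|\tfrac12(1+B)\zeta'\bigr\|^2 = \tfrac12 \|\zeta_{r_i-1}\|^2 \; .$$
The squared norm is thus at least halved at $D-L+1$ distinct times, and it never increases.
\end{proof}

\begin{lemma} \label{lem.norm}
Put $T = \frac14 \bigl(\kappa(s) + \kappa(s)^* + \kappa(t) + \kappa(t)^*\bigr)$. Then $\|P_e T P_e\| \leq \theta := \frac{5}{4\sqrt2} < \frac{9}{10}$.
\end{lemma}
\begin{proof}
Let $(g_n)_{n \geq 0}$ be the simple random walk on $\F_2$ starting at $e$. Expanding the power gives
$$(P_e T P_e)^n = \E \bigl( P_{g_0} P_{g_1} \cdots P_{g_n} \, \kappa(g_n) \bigr) \; .$$
The operator $P_e T P_e$ is self-adjoint. Applying Lemma \ref{lem.path} to the adjoints of these products, we get
$$\|P_e T P_e\|^n = \|(P_e T P_e)^n\| \leq 2^{(L-1)/2} \; \E \bigl( 2^{-|g_n|/2} \bigr) \; .$$
At each step, $|g_n|$ increases by $1$ with conditional probability at least $3/4$, and otherwise decreases by $1$. Since $\frac34 \cdot 2^{-1/2} + \frac14 \cdot 2^{1/2} = \theta$, it follows that $\E(2^{-|g_n|/2}) \leq \theta^n$. Taking $n$-th roots and letting $n \to \infty$ removes the factor that depends on $L$.
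\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.gap}]
Suppose that $\xi$ is a unit vector with $\|U(g)\xi - \xi\| \leq 1/1800$ for $g \in \{s,t,a,b\}$. View $U$ as a covariant representation of $\Lambda \actson^\gamma C(X)$ and let $\nu$ be the spectral measure of $\xi$ on $X$. For $\lambda \in \Lambda$, the spectral measure of $U(\lambda)\xi$ is $\lambda_* \nu$. Hence, in the total variation norm,
$$\|\lambda_*\nu - \nu\| \leq 2 \, \|U(\lambda)\xi - \xi\| \; .$$
Let $m$ be a convex combination, with strictly positive coefficients, of all the measures $\lambda_* \nu$. Then $m$ is quasi-invariant. Consider the unit vector $\eta = (d\nu/dm)^{1/2} \in \rL^2(X,m)$. Since $\kappa(\lambda) \eta = (d\lambda_*\nu/dm)^{1/2}$, we have
$$\|\kappa(\lambda)\eta - \eta\|^2 \leq \|\lambda_*\nu - \nu\| \leq 1/900 \quad\text{for } \lambda \in \{s,t,a\} \; .$$
Also $\|B_e \eta - \eta\| = \|U(b)\xi - \xi\|$. So, each of $\kappa(s),\kappa(t),A_e,B_e$ moves $\eta$ by at most $1/30$. The same then holds for $T$ and for $P_e$. We conclude that $\|P_e T P_e \eta - \eta\| \leq 1/10$, contradicting Lemma \ref{lem.norm}.
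\end{proof}

\section{Lifting automorphisms of rooted trees} \label{sec.lift}

Fix positive integers $(m_k)_{k \geq 1}$. Put $Z_k = [m_1] \times \cdots \times [m_k]$ and let $Z = \prod_{k \geq 1} [m_k]$ carry the uniform product measure. A \emph{tree automorphism} is a map $g : Z \to Z$ of the form
$$g(x)_{k+1} = g_{(x_1,\ldots,x_k)}(x_{k+1}) \quad\text{for all } k \geq 0 \; ,$$
where $g_w$ is a permutation of $[m_{k+1}]$ for each $w \in Z_k$. The tree automorphisms form a metrizable profinite group $P$ that preserves the measure. We call $g$ \emph{finitary} if only finitely many $g_w$ are nontrivial. The finitary automorphisms are dense in $P$ and act transitively on every $Z_k$.

\begin{lemma} \label{lem.null}
Put $\gamma_i = t^{2^i} s t^{-2^i}$ for $i \geq 1$, and let $H$ be the closure in $\Fh$ of $\Lambda_0 = \langle \gamma_i \mid i \geq 1 \rangle$. For every sequence $w_i \to 1$ in a profinite group $P$, there is a continuous homomorphism $\psi : H \to P$ with $\psi(\gamma_i) = w_i$.
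\end{lemma}
\begin{proof}
The $\gamma_i$ are a free basis of $\Lambda_0$, so $\psi$ is well defined on $\Lambda_0$. It suffices to prove continuity for the topology induced by $\Fh$. Let $Q$ be a finite continuous quotient of $P$ and let $q_i \in Q$ be the image of $w_i$. Take $I$ such that $q_i = 1$ for $i > I$, and put $C = \Z/2^{I+1}\Z$. Define $f \in Q^C$ by $f(-2^i) = q_i$ for $1 \leq i \leq I$, and $f = 1$ elsewhere. In particular $f(0) = 1$.

Let $\Theta : \F_2 \to Q^C \rtimes C$ send $s$ to $f$ and $t$ to the generator $1$ of $C$. Then $\Theta(\gamma_i)$ belongs to $Q^C$, and its value at $0$ is $f(-2^i) = q_i$ for all $i \geq 1$. So, the map $\Lambda_0 \to Q$ is trivial on $\Lambda_0 \cap \ker \Theta$, and $\ker \Theta$ has finite index in $\F_2$.
\end{proof}

\begin{proposition} \label{prop.lift}
Let $\Delta$ be a countable group of tree automorphisms of $Z$. There is a measure preserving map $\rho : \Fh \to Z$ with the following property. Whenever $T$ is a pmp automorphism of $Z$ with $T(x) \in \Delta x$ almost everywhere, there exists $\widetilde{T} \in [\cR_0]$ such that $\rho \circ \widetilde{T} = T \circ \rho$ almost everywhere.
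\end{proposition}
\begin{proof}
The automorphisms $g$ for which at most one $g_w$ is nontrivial generate the finitary group. They can be listed as a sequence converging to $1$, because only finitely many of them act nontrivially on a given $Z_k$. Enumerate $\Delta$ as $(\delta_i)$ and choose finitary $f_i$ with $f_i^{-1} \delta_i \to 1$. Merging the two sequences, we find $w_i \to 1$ such that the group $\langle w_i \mid i \geq 1\rangle$ contains $\Delta$ and all finitary automorphisms.

Take $\psi : H \to P$ as in Lemma \ref{lem.null}. A Borel section of $\Fh \to H \backslash \Fh$ gives a Borel map $r : \Fh \to H$ with $r(hy) = h r(y)$ for all $h \in H$. Fix $x_0 \in Z$ and put $\rho(y) = \psi(r(y)) x_0$. Then
$$\rho(hy) = \psi(h) \rho(y) \quad\text{for all } h \in H, \; y \in \Fh \; .$$
The image of the Haar measure under $\rho$ is invariant under all finitary automorphisms, and hence is the uniform measure.

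Given $T$, partition $Z$, up to a null set, into Borel sets $E_i$ on which $T$ equals $\delta_i$. Choose $h_i \in \Lambda_0 \subset \F_2$ with $\psi(h_i) = \delta_i$, and let $\widetilde{T}$ be equal to $h_i$ on $\rho^{-1}(E_i)$. The sets $h_i \rho^{-1}(E_i) = \rho^{-1}(T E_i)$ partition $\Fh$ up to a null set. So, $\widetilde{T}$ belongs to $[\cR_0]$, and it lifts $T$.
\end{proof}

\section{Weakly compact actions are covered by the profinite \\ completion} \label{sec.cover}

This section is devoted to the next theorem, which we prove in four steps.

\begin{theorem} \label{thm.cover}
Let $(\vphi_i)_{i \geq 1}$ be pmp automorphisms of a standard probability space $(X,\mu)$ that generate a weakly compact action. Then there are $\widetilde{T}_i \in [\cR_0]$ and a measure preserving map $\pi : \Fh \to X$ such that $\pi \circ \widetilde{T}_i = \vphi_i \circ \pi$ almost everywhere, for all $i$.
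\end{theorem}

Passing to a shift model, we may assume that $X$ is a Cantor set with a compatible metric $d_X \leq 1$, and that the $\vphi_i$ are homeomorphisms. All finite sets carry the uniform probability measure.

A \emph{model} is a nonempty finite set $Y$ with a map $\ell : Y \to X$ and permutations $(\si_i)_{i \geq 1}$ of $Y$. We denote by $\nu_i$ the distribution on $X \times X$ of $y \mapsto (\ell(y),\ell(\si_i y))$. The first step is well known, cf.\ \cite{Bo03,Ke12}, and does not use weak compactness.

\begin{step}[\bf Finite models] \label{step.models}
There is a sequence of models along which $\nu_i \to (\id \times \vphi_i)_* \mu$ weakly$^*$, for every $i$.
\end{step}
\begin{proof}[Proof of Step~\ref{step.models}]
Fix $k \in \N$ and a finite clopen partition $\cP$ of $X$. For $A,B \in \cP$ and $i \leq k$, the numbers $c_A = \mu(A)$ and $c^i_{AB} = \mu(A \cap \vphi_i^{-1} B)$ are a nonnegative solution of
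$$\sum_A c_A = 1 \; , \qquad \sum_B c^i_{AB} = c_A \; , \qquad \sum_A c^i_{AB} = c_B \; .$$
The nonnegative solutions form a rational polytope. Replace ours by an arbitrarily close rational solution, with common denominator $D$. Let $Y$ be the disjoint union of sets $Y_A$ of size $D c_A$, and let $\ell$ map $Y_A$ into $A$. For $i \leq k$, the equations allow us to choose a permutation $\si_i$ sending exactly $D c^i_{AB}$ points of $Y_A$ into $Y_B$, for all $A,B$. Put $\si_i = \id$ for $i > k$. Now let $k \to \infty$, while the mesh of $\cP$ and the approximation errors tend to $0$.
\end{proof}

\begin{step}[\bf Almost invariant couplings] \label{step.couplings}
Let $k \in \N$ and $\eps > 0$. Whenever $(Y,\ell,\si)$ and $(Y',\ell',\si')$ are sufficiently far in the sequence of Step~\ref{step.models}, there is a probability measure $\om$ on $Y \times Y'$, with rational weights and uniform marginals, such that
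$$\|(\si_i \times \si'_i)_* \om - \om\|_1 \leq \eps \quad\text{for } i \leq k \; , \qquad \int d_X(\ell(y),\ell'(y')) \, d\om(y,y') \leq \eps \; .$$
\end{step}
\begin{proof}[Proof of Step~\ref{step.couplings}]
Put $\delta = \eps/13$ and take $\eta_n$ as in Definition \ref{def.wc}. Apply the second condition of that definition to unitaries taking distinct constant values on the atoms of a fine clopen partition. This gives $\int d_X \, \eta_n^2 \, d(\mu \times \mu) \to 0$. Approximating a suitable $\eta_n^2$ in $\rL^1$, we find a continuous function $f \geq 0$ on $X \times X$ such that
\begin{itemize}
\item both marginal densities of $f$ are at $\rL^1$-distance less than $\delta$ from $1$,
\item $\|f \circ (\vphi_i \times \vphi_i) - f\|_1 < \delta$ for $i \leq k$,
\item $\int d_X \, f \, d(\mu \times \mu) < \delta$.
\end{itemize}
Define $F(y,y') = f(\ell(y),\ell'(y'))$ on $Y \times Y'$. We have
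$$\|F \circ (\si_i \times \si'_i) - F\|_1 = \iint |f(x_2,x_2') - f(x_1,x_1')| \; d\nu_i(x_1,x_2) \, d\nu'_i(x_1',x_2') \; ,$$
and this depends weak$^*$ continuously on the pair $(\nu_i,\nu'_i)$. The errors in the marginals of $F$, and the average of $d_X(\ell(y),\ell'(y')) F(y,y')$, depend continuously on the distributions of $\ell$ and $\ell'$. So, once both models are far enough in the sequence, $F$ satisfies the analogues of all three estimates.

It remains to correct the marginal densities $F_1,F_2$ of $F$. Put
$$F'(y,y') = \frac{F(y,y')}{\max(F_1(y),1) \, \max(F_2(y'),1)} \; .$$
Its marginals $F'_1,F'_2$ are at most $1$, and $\|F - F'\|_1 \leq \int (F_1 - 1)_+ + \int (F_2-1)_+ \leq 2\delta$. Thus $r := 1 - \int F'$ lies in $[0,3\delta]$. The function
$$F'' = F' + r^{-1} \, (1-F'_1) \otimes (1-F'_2) \; ,$$
with the last term omitted if $r = 0$, is nonnegative and has both marginals equal to $1$. Also $\|F''-F\|_1 \leq 5\delta$. The couplings of two uniform measures form a rational polytope, so we can take a rational coupling $\om$ whose density is within $6\delta$ of $F$. The two quantities in the statement are then at most $13\delta$ and $7\delta$.
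\end{proof}

Passing to a subsequence, we get models $(Y_k,\ell_k,\si^k)$ and couplings $\om_k$ on $Y_k \times Y_{k+1}$ that satisfy Step~\ref{step.couplings} for $i \leq k$ and $\eps = 2^{-k}$.

\begin{step}[\bf Placing all models on one rooted tree] \label{step.tree}
There are integers $(m_k)$ and, with the notations of Section \ref{sec.lift}, maps $p_k : Z \to Y_k$ and pmp homeomorphisms $g_{k,i}$ of $Z$ such that
\begin{enumerate}
\item the joint distribution of $(p_k,p_{k+1})$ is $\om_k$,
\item $p_k \circ g_{k,i} = \si^k_i \circ p_k$,
\item for $i \leq k$, the set where $g_{k+1,i} \neq g_{k,i}$ has measure at most $2^{-k}$,
\item on each cylinder set determined by a point of $Z_k$, the map $g_{k,i}$ agrees with a tree automorphism.
\end{enumerate}
\end{step}
\begin{proof}[Proof of Step~\ref{step.tree}]
We construct by induction maps $p_k : Z_k \to Y_k$ with fibers of equal size, and permutations $T^k_i$ of $Z_k$ with $p_k T^k_i = \si^k_i p_k$. Start with $Z_1 = Y_1$, $p_1 = \id$ and $T^1_i = \si^1_i$.

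Assume that stage $k$ is done. Put $c(y,y') = |Y_k| \, \om_k(y,y')$ and let $m = m_{k+1}$ be a common denominator of these transition probabilities. For each $y \in Y_k$, choose $q_y : [m] \to Y_{k+1}$ taking the value $y'$ exactly $m \, c(y,y')$ times. On $Z_{k+1} = Z_k \times [m]$, define
$$p_{k+1}(w,j) = q_{p_k(w)}(j) \; .$$
The joint distribution of $p_k$ and $p_{k+1}$ is $\om_k$. In particular, the fibers of $p_{k+1}$ have equal size.

Fix $i$ and write $\si = \si^k_i$, $\si' = \si^{k+1}_i$. For each $y \in Y_k$, we can choose a permutation $\be^k_{i,y}$ of $[m]$ such that the equality $q_{\si y}(\be^k_{i,y}(j)) = \si' q_y(j)$ holds for exactly
$$m \sum_{y'} \min\bigl( c(y,y') \, , \, c(\si y,\si' y') \bigr)$$
values of $j$. Define the permutation $S(w,j) = (T^k_i w \, , \, \be^k_{i,p_k(w)}(j))$ of $Z_{k+1}$, and let $E$ be the set where $p_{k+1} S = \si' p_{k+1}$. The complement of $E$ has measure $\frac12 \|(\si \times \si')_* \om_k - \om_k\|_1$, which is at most $2^{-k}$ if $i \leq k$.

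For every $y'$, the map $S$ sends $E \cap p_{k+1}^{-1}(y')$ injectively into $p_{k+1}^{-1}(\si' y')$. Extend each of these injections to a bijection between the two fibers. This defines a permutation $T^{k+1}_i$ that agrees with $S$ on $E$ and satisfies $p_{k+1} T^{k+1}_i = \si' p_{k+1}$. The induction is complete.

View the $p_k$ as maps on $Z$ and put
$$g_{k,i}(x) = \bigl( \, T^k_i(x_1,\ldots,x_k) \, , \; \be^k_{i,p_k(x)}(x_{k+1}) \, , \; \be^{k+1}_{i,p_{k+1}(x)}(x_{k+2}) \, , \; \ldots \, \bigr) \; .$$
Since $p_n(x)$ only depends on $x_1,\ldots,x_n$, this map sends every cylinder of level $k$ onto a cylinder of level $k$ by an isomorphism of the subtrees below them. Such an isomorphism extends to a tree automorphism, which proves 4. Properties 1 and 2 hold by construction. Finally, $g_{k+1,i}(x) = g_{k,i}(x)$ whenever $(x_1,\ldots,x_{k+1}) \in E$, which proves 3.
\end{proof}

\begin{step}[\bf Passing to the limit] \label{step.limit}
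There are a countable group $\Delta$ of tree automorphisms, pmp automorphisms $T_i$ of $Z$ with $T_i(x) \in \Delta x$ almost everywhere, and a measure preserving map $\pi_0 : Z \to X$ such that $\pi_0 \circ T_i = \vphi_i \circ \pi_0$ almost everywhere.
\end{step}
\begin{proof}[Proof of Step~\ref{step.limit}]
By property 3 and the Borel--Cantelli lemma, the sequences $(g_{k,i}(x))_k$ and $(g_{k,i}^{-1}(x))_k$ are eventually constant for almost every $x$. Their limits define a pmp automorphism $T_i$ and its inverse. Let $\Delta$ be generated by the countably many tree automorphisms given by property 4. Then $T_i(x) \in \Delta x$ almost everywhere.

Put $\pi_k = \ell_k \circ p_k$. By property 1, $\int d_X(\pi_k,\pi_{k+1}) \leq 2^{-k}$. So, $\pi_k$ converges almost everywhere to a map $\pi_0$. The distribution of $\pi_k$ is that of $\ell_k$, and hence $\pi_0$ has distribution $\mu$. By property 2, the joint distribution of $(\pi_k \, , \, \pi_k \circ g_{k,i})$ is the measure $\nu_i$ of the $k$-th model, which tends to $(\id \times \vphi_i)_* \mu$. Since this pair converges in measure to $(\pi_0 \, , \, \pi_0 \circ T_i)$, we get $\pi_0 \circ T_i = \vphi_i \circ \pi_0$ almost everywhere.
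\end{proof}

To finish the proof of Theorem \ref{thm.cover}, apply Proposition \ref{prop.lift} to $\Delta$ and the $T_i$, and put $\pi = \pi_0 \circ \rho$. \qed

\section{Proofs of the results of Section \ref{sec.main}} \label{sec.proofs}

\begin{proof}[Proof of Theorem \ref{thm.groups}]
The generator $a$ acts trivially on $V/\langle z \rangle$. So, $G_\al/\langle z \rangle$ embeds into $\bigl((\Z/2\Z) \wr \F_2\bigr) \times \Lambda$, where the first component uses the retraction $\Lambda \to \F_2$ that kills $a$. By the facts recalled in Section \ref{sec.prelim}, $G_\al$ has the Haagerup property.

Let $\al \neq \be$ and let $\pi : G_\al \to \cU(N)$ and $\pi' : G_\be \to \cU(N)$ be homomorphisms. Define the projections $p = (1-\pi(z))/2$ and $q = (1-\pi'(z))/2$, and put
$$\delta = \max_{g \in \{s,t,a,b,z\}} \|\pi(g) - \pi'(g)\|_2 \; .$$
We claim that
\begin{equation} \label{eq.separated}
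\|p\|_2 \leq 1801 \, \delta \; .
\end{equation}
On the Hilbert space $p \rL^2(N) q$, define $U(g) \zeta = \pi(g) \zeta \pi'(g)^*$ whenever $g \in \Lambda$ or $g = b_h$. The $U(b_h)$ are commuting self-adjoint unitaries, and $U(g) U(b_h) U(g)^* = U(b_{gh})$ for $g \in \F_2$. Conjugation by $U(a)$ multiplies $U(b_h)$ by $-1$ once if $|h| \in \al$, and once if $|h| \in \be$. So, setting $U(z) = -1$, we obtain a unitary representation of $G_\gamma$, where $\gamma = \al \triangle \be$ is nonempty.

For $g \in \{s,t,a,b\}$, the vector $\xi = pq$ satisfies
$$\|U(g)\xi - \xi\|_2 = \|p \, (\pi(g)\pi'(g)^* - 1) \, q\|_2 \leq \delta \; .$$
Proposition \ref{prop.gap} gives $\|pq\|_2 \leq 1800 \, \delta$. Since $\|p - pq\|_2 \leq \|p-q\|_2 \leq \delta$, the claim follows.

Fix $k \in \N$ and consider all $\al$ that admit a homomorphism $\pi_\al : G_\al \to \cU(N)$ with $\|1-\pi_\al(z)\|_2 \geq 2/k$. By \eqref{eq.separated}, the tuples $(\pi_\al(g))_{g \in \{s,t,a,b,z\}}$ form a uniformly separated subset of the separable space $\rL^2(N)^5$. There are thus only countably many such $\al$. Taking the union over $k$ ends the proof.
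\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
First let $n \geq 3$. View $\Lambda$ as a free factor of $\F_n$, with retraction $r : \F_n \to \Lambda$. Let $\F_n$ act on $X$ through $r$ and the action $\Lambda \actson^\al X$ of Definition \ref{def.Galpha}. This action is ergodic, because $\F_2$ acts by the Bernoulli shift. Let $\F_n \actson Y = \{\pm 1\}^{\F_n}$ be the Bernoulli action, which is free and mixing. The diagonal action on $X_\al := X \times Y$ is then free and ergodic.

The formula $(f_1 \otimes f_2) u_g \mapsto f_1 u_{r(g)} \otimes f_2 u_g$ defines an embedding
$$M_\al \; \hookrightarrow \; \bigl(\rL^\infty(X) \rtimes_\al \Lambda\bigr) \ovt \bigl(\rL^\infty(Y) \rtimes \F_n\bigr) \; .$$
The first tensor factor has the Haagerup property by \eqref{eq.corner} and Theorem \ref{thm.groups}. The second one is the group von Neumann algebra of $(\Z/2\Z) \wr \F_n$. Hence $M_\al$ has the Haagerup property.

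Since $M_\al$ contains $\rL^\infty(X) \rtimes_\al \Lambda$, there is a homomorphism $G_\al \to \cU(M_\al)$ sending $z$ to $-1$. Suppose that $M_\al$ embeds into $p (\M_k(\C) \otimes N) p$ for a nonzero projection $p$. Adding $1-p$, we get a homomorphism $G_\al \to \cU(\M_k(\C) \otimes N)$ sending $z$ to $1-2p \neq 1$. By Theorem \ref{thm.groups}, for each $k$ this happens for at most countably many $\al$.

For $n = 2$, induce the actions of $\F_3$ from a subgroup of index $2$ in $\F_2$. The induced actions are free and ergodic, and their crossed products are the $2 \times 2$ matrix amplifications of the previous ones.
\end{proof}

For the last two proofs, fix a decreasing sequence $(\Gamma_k)$ of finite index normal subgroups of $\F_2$ such that $\Fh = \varprojlim \F_2/\Gamma_k$. Then $M_0$ is generated by the increasing sequence of subalgebras
$$\ell^\infty(\F_2/\Gamma_k) \rtimes \F_2 \; \cong \; \M_{[\F_2 : \Gamma_k]}(\C) \otimes \rL(\Gamma_k) \; .$$
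So, $M_0$ has both the CMAP and the Haagerup property.

\begin{proof}[Proof of Theorem \ref{thm.universal}]
The implication $1 \Rightarrow 2$ is Theorem \ref{thm.OP}. We get $3 \Rightarrow 4$ from the remark on class bijective extensions in Section \ref{sec.prelim}. Next, $4 \Rightarrow 5$ holds because $M_0$ has the CMAP, and $5 \Rightarrow 1$ is trivial.

Assume 2 and let $(\theta_i : E_i \to F_i)_{i \geq 1}$ be a treeing of $\cR$, where the $E_i$ may be empty. After subdividing, we may assume that $E_i \cap F_i = \emptyset$. Then $\theta_i$ extends to an involution $\vphi_i \in [\cR]$. The $\vphi_i$ generate a weakly compact action, so Theorem \ref{thm.cover} provides $\widetilde{T}_i \in [\cR_0]$ and $\pi : \Fh \to X$.

Let $\widetilde{\theta}_i$ be the restriction of $\widetilde{T}_i$ to $\pi^{-1}(E_i)$. Its range is $\pi^{-1}(F_i)$. Let $\cS \subset \cR_0$ be the subrelation generated by the $\widetilde{\theta}_i$. Outside a null set, a word in the $\widetilde{\theta}_i$ is defined at $y$ exactly when the same word in the $\theta_i$ is defined at $\pi(y)$, and $\pi$ intertwines the two words. So, $\pi$ maps the $\cS$-class of $y$ onto the $\cR$-class of $\pi(y)$. If two points in this $\cS$-class have the same image, a reduced word joining them has a fixed point in $X$. Since $(\theta_i)$ is a treeing, this word is trivial and the two points coincide. This proves 3.

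For a free, weakly compact action of a countable free group, the same argument applies directly with $\theta_i = \vphi_i$ running through a free basis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.group}]
By Theorem \ref{thm.universal}, all the algebras in question embed into $M_0$, and hence have the Haagerup property. It remains to embed $M_0$ into a group factor.

Put $I = \bigsqcup_k \F_2/\Gamma_k$ and $G_0 = \Z^{(I)} \rtimes \F_2$. Then $\rL(G_0)$ is the crossed product of the generalized Bernoulli action $\F_2 \actson [0,1]^I$. For almost every $x \in [0,1]^I$, all coordinates are distinct. Let $c_1 \in \F_2/\Gamma_1$ be the coset with the largest coordinate $x(c_1)$. Inductively, let $c_{k+1} \in \F_2/\Gamma_{k+1}$ be the coset with the largest coordinate among those contained in $c_k$.

The map $x \mapsto (c_k)_k \in \Fh$ is $\F_2$-equivariant. Its distribution is invariant under the dense subgroup $\F_2$, and therefore is the Haar measure. It follows that $M_0$ embeds into $\rL(G_0)$. We can take the ICC group $G = G_0 * \Z$.
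\end{proof}

\begin{thebibliography}{99}\setlength{\itemsep}{0pt}
\bibitem{Bo03} L. Bowen, Periodicity and circle packings of the hyperbolic plane. \emph{Geom. Dedicata} {\bf 102} (2003), 213--236.
\bibitem{CCJJV} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg and A. Valette, \emph{Groups with the Haagerup property.} Progress in Mathematics {\bf 197}, Birkh\"auser, 2001.
\bibitem{CDI23} I. Chifan, D. Drimbe and A. Ioana, Embedding universality for II$_1$ factors with property (T). \emph{Adv. Math.} {\bf 417} (2023), art.\ 108934.
\bibitem{Ch83} M. Choda, Group factors of the Haagerup type. \emph{Proc. Japan Acad. Ser. A} {\bf 59} (1983), 174--177.
\bibitem{Co80} A. Connes, A factor of type II$_1$ with countable fundamental group. \emph{J. Operator Theory} {\bf 4} (1980), 151--153.
\bibitem{CSV12} Y. Cornulier, Y. Stalder and A. Valette, Proper actions of wreath products and generalizations. \emph{Trans. Amer. Math. Soc.} {\bf 364} (2012), 3159--3184.
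\bibitem{DCH85} J. De Canni\`ere and U. Haagerup, Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups. \emph{Amer. J. Math.} {\bf 107} (1985), 455--500.
\bibitem{GP05} D. Gaboriau and S. Popa, An uncountable family of nonorbit equivalent actions of $\F_n$. \emph{J. Amer. Math. Soc.} {\bf 18} (2005), 547--559.
\bibitem{GJNS22} W. Gangbo, D. Jekel, K. Nam and D. Shlyakhtenko, Duality for optimal couplings in free probability. \emph{Comm. Math. Phys.} {\bf 396} (2022), 903--981.
\bibitem{Go97} D. Gottesman, \emph{Stabilizer codes and quantum error correction.} PhD thesis, Caltech, 1997.
\bibitem{Jo02} P. Jolissaint, Haagerup approximation property for finite von Neumann algebras. \emph{J. Operator Theory} {\bf 48} (2002), 549--571.
\bibitem{Ke12} A.S. Kechris, Weak containment in the space of actions of a free group. \emph{Israel J. Math.} {\bf 189} (2012), 461--507.
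\bibitem{Ma26} M. Ma, Embeddings of ultraproducts into group von Neumann algebras. \emph{Preprint}, arXiv:2611.04926.
\bibitem{NPS07} R. Nicoara, S. Popa and R. Sasyk, On II$_1$ factors arising from 2-cocycles of w-rigid groups. \emph{J. Funct. Anal.} {\bf 242} (2007), 230--246.
\bibitem{Oz04} N. Ozawa, There is no separable universal II$_1$-factor. \emph{Proc. Amer. Math. Soc.} {\bf 132} (2004), 487--490.
\bibitem{Oz12} N. Ozawa, Examples of groups which are not weakly amenable. \emph{Kyoto J. Math.} {\bf 52} (2012), 333--344.
\bibitem{OP10} N. Ozawa and S. Popa, On a class of II$_1$ factors with at most one Cartan subalgebra. \emph{Ann. of Math.} {\bf 172} (2010), 713--749.
\bibitem{Po86} S. Popa, \emph{Correspondences.} INCREST preprint, 1986.
\bibitem{Po06} S. Popa, On a class of type II$_1$ factors with Betti numbers invariants. \emph{Ann. of Math.} {\bf 163} (2006), 809--899.
\end{thebibliography}

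\end{document}
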